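\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\rem}{\vskip 4pt\noindent{\it Remark.}\ }
\newcommand{\step}[1]{\vskip 6pt\noindent{\bf #1}\ }
\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}
\def\bH{{\bf H}}\def\cH{{\cal H}}\def\gs{{\mathfrak s}}
\def\cD{{\cal D}}\def\cP{{\cal P}}\def\cW{{\cal W}}
\def\cU{{\cal U}}\def\cV{{\cal V}}\def\cB{{\cal B}}
\def\la{\lambda}\def\La{\Lambda}\def\s{\sigma}\def\ve{\varepsilon}
\def\G{\Gamma}\def\wt{\widetilde}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{The inverse problem for the perturbed\\ harmonic oscillator in several dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
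\maketitle

\begin{abstract}
\noindent We study the operator $T_q=-\Delta+\sum\omega_i^2x_i^2+q(x)$ in $L^2(\R^d)$, $d\ge2$, where $q$ is a smooth decaying real potential and $\omega$ satisfies a Diophantine condition of full measure. We characterize the spectra of these operators up to rapidly decreasing sequences. We prove that, near $q=0$, the potentials isospectral to the oscillator form an analytic graph over the space of all potentials with zero even part, and that every small rapidly decreasing perturbation of the whole spectrum is attained exactly. Moreover, the potentials which admit isospectral deformations depending on functions of $d$ variables are dense.
\end{abstract}

\section{Introduction}

Let $d\ge2$ and $\omega\in(0,\infty)^d$. This paper deals with the Schr\"odinger operator
$$
T_q=-\Delta+\omega_1^2x_1^2+\dots+\omega_d^2x_d^2+q(x)\qquad\text{in }L^2(\R^d).
$$
For a vector or a number $k$ we write $|k|=\sum|k_i|$, $\langle k\rangle=1+|k|$ and $\Pi(k)=\prod\langle k_i\rangle$. The potential is taken from the Fr\'echet space
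$$
\bH=\Bigl\{q\in C^\infty(\R^d,\R):\ \sup_x\,|\partial^\alpha q(x)|\prod_i\langle x_i\rangle^{1-\ve+\alpha_i}<\infty\ \text{ for all }\alpha\in\Z_+^d,\ \ve>0\Bigr\},
$$
which contains the real Schwartz functions. Here $\Z_+=\{0,1,2,\dots\}$.

The operator $T_0$ has the eigenvalues $\la_n^0=\sum\omega_i(2n_i+1)$, $n\in\Z_+^d$, and its normalized eigenfunctions $\psi_n$ are products of Hermite functions. The spectrum $\s(T_q)$ is discrete for every $q\in\bH$, and we always count it with multiplicities. The inverse problem asks two questions: i)~which sequences are spectra of the operators $T_q$; ii)~how large is the set
$$
\Iso(q)=\{q'\in\bH:\ \s(T_{q'})=\s(T_q)\},
$$
and what are natural coordinates on it?

For $d=1$ much is known. McKean and Trubowitz \cite{MT} and Levitan \cite{L} described the isospectral class of the oscillator among rapidly decaying perturbations. Chelkak, Kargaev and Korotyaev \cite{CKK} characterized the spectral data for $q',xq\in L^2(\R)$, in the spirit of the book \cite{PT}. Chelkak and Korotyaev \cite{CK} started from the three-dimensional oscillator with a radial perturbation and solved the inverse problem for its first partial wave, which is an operator on the half-line.

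For $d\ge2$ the Gelfand--Levitan equation and the Darboux transform are not available, and most results assert rigidity; see \cite{ERT} for flat tori. If the spectrum is given for all small values of the Planck constant, then at a non-resonant well it determines the Taylor series of a potential which is even in each variable \cite{GU}. This symmetry was weakened in \cite{H} and recently in \cite{W}; see \cite{GUW} for perturbations of the isotropic oscillator. The isospectral families that we know of come from algebraic mechanisms, such as separation of variables and intertwining operators \cite{KTV} or torus actions \cite{GS}. We are not aware of a multidimensional analogue of the results of \cite{MT}, \cite{CKK}, \cite{CK}.

We obtain such an analogue under the following assumption, which is in force throughout: for some $c>0$ and $\eta\in(0,1]$,
\begin{equation}\label{Dio}
|\omega\cdot k|\,\Pi(k)\ge c\,|k|^\eta,\qquad k\in\Z^d\setminus\{0\}.
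\end{equation}
It holds for almost every $\omega$ and for all rationally independent algebraic $\omega_i$ (see A.1). An example is the potential $x_1^2+2x_2^2+3x_3^2$. The outcome is the opposite of rigidity. A function on $\R^d$ has $2^d$ components of definite parity. Near the oscillator, $2^d-1$ of them can be chosen freely, and the remaining one is then fixed by the spectrum.

There are two obstacles. The gaps between the eigenvalues tend to zero and are typically much smaller than the shifts produced by $q$. Also, the correction which restores the spectrum must be a multiplication operator. Small denominator schemes with a counterterm that commutes with the unperturbed operator go back to Craig \cite{C}, Bellissard, Lima and Scoppola \cite{BLS} and P\"oschel \cite{P}; see also Arnaiz \cite{A}. Our counterterm has a full matrix, and it is recovered from its main diagonal by an inversion of Abel type, which loses derivatives in the usual norms.

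The proofs rest on four points.\\
i) All diagonals of the matrix of a potential which have the same parity have the same $\ell^2$ norm. This suggests a space of matrices in which the passage from the main diagonal to the potential has norm one. For $d=1$ the main diagonal was analyzed in \cite{CKK}, \cite{CK} by means of generating functions.\\
ii) Division by $\la_m^0-\la_n^0$, that is, the operation $\G$ of Friedrichs \cite{Fr}, maps this space into a Wiener-type algebra which acts on it.\\
iii) A Nash--Moser iteration with an approximate inverse, as in Zehnder \cite{Z}, gives exact solutions.\\
iv) An arithmetic argument shows that a small isospectral perturbation cannot permute the eigenvalues. This gives uniqueness.

\section{Main results}

We call a function {\it even} if it is even in each variable. Then $\bH=\bH_{even}\oplus\bH_{odd}$, where $\bH_{odd}$ consists of the potentials whose average over the $2^d$ changes of signs of the coordinates vanishes. Let $\nabla_i$ be the forward difference in $n_i$. The {\bf space of spectral data} is
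$$
\cH=\Bigl\{\mu:\Z_+^d\to\R:\ \sup_n\,|\nabla^\alpha\mu_n|\prod_i\langle n_i\rangle^{\frac12-\ve+\alpha_i}<\infty\ \text{ for all }\alpha\in\Z_+^d,\ \ve>0\Bigr\}.
$$
It contains the space $\gs$ of rapidly decreasing sequences, with the norms $|\mu|_r=\sup\langle n\rangle^r|\mu_n|$. The first theorem describes all spectra modulo $\gs$. It requires no smallness.

\begin{theorem}\label{T1}
(i) For each $q\in\bH$ there is $\mu\in\cH$ such that $\s(T_q)=\{\la_n^0+\mu_n\}_{n\in\Z_+^d}$.\\
(ii) For each $\mu\in\cH$ and each $p\in\bH_{odd}$ there are $e\in\bH_{even}$ and $\mu'\in\gs$ such that $\s(T_{p+e})=\{\la_n^0+\mu_n+\mu'_n\}_{n\in\Z_+^d}$.
\end{theorem}

\rem In general the term $\mu'$ cannot be dropped, since the lowest eigenvalue is simple.
\vskip 4pt

Our central result is exact. A mapping between open sets of real Fr\'echet spaces is called {\it real-analytic} if it extends to a complex neighborhood as an analytic mapping, that is, a continuous mapping which is holomorphic on complex lines.

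\begin{theorem}\label{T2}
There are neighborhoods of zero $\cU\subset\bH_{odd}\times\gs$ and $\cV\subset\bH_{even}$, and a real-analytic mapping $e:\cU\to\cV$ with $e(0,0)=0$, such that for all $(p,\mu)\in\cU$ and $f\in\cV$
$$
\s(T_{p+f})=\{\la_n^0+\mu_n\}_{n\in\Z_+^d}\quad\Longleftrightarrow\quad f=e(p,\mu).
$$
In particular, near zero the set $\Iso(0)$ coincides with the graph $\{p+e(p,0)\}$ over a neighborhood of zero in $\bH_{odd}$.
\end{theorem}

\rem i) These families are not trivial. If $T_q$ and $T_{q'}$ differ by a Euclidean motion, then this motion preserves $\sum\omega_i^2x_i^2$, so it is one of the $2^d$ changes of signs. Also, since $q\to0$ at infinity, $T_q$ separates in Cartesian coordinates only if $q=0$.\\
ii) Some non-resonance condition is necessary. Let $\omega\cdot(m-n)=0$, where $m-n$ is a primitive vector, and let $p=\psi_m\psi_n\in\bH_{odd}$. For every even $f$ we have $((p+f)\psi_n,\psi_m)>0$. Hence $t(p+f)+o(t)$ splits the eigenvalue $\la_m^0=\la_n^0$ to first order in $t$.
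\vskip 4pt

The next statement is a local multidimensional counterpart of the two spectra theorem on the half-line \cite[Theorem 2.2]{CK}. For $\iota\in\{0,1\}^d$ let $T_q^\iota$ be our operator in $L^2(\R_+^d)$, with the Neumann condition on the face $x_i=0$ if $\iota_i=0$ and the Dirichlet condition if $\iota_i=1$.

\begin{corollary}\label{C3}
If $(0,\mu)\in\cU$, then exactly one $q\in\cV$ satisfies
$\s(T_q^\iota)=\{\la_n^0+\mu_n\}_{n\equiv\iota\ ({\rm mod}\ 2)}$ for all $\iota\in\{0,1\}^d$.
\end{corollary}

The last theorem concerns potentials of arbitrary size.

\begin{theorem}\label{T4}
Let $q_0\in\bH$, $\mu\in\gs$, and let ${\cal O}$ be a neighborhood of $q_0$ in $\bH$.\\
(i) There is $q\in{\cal O}$ such that $q-q_0$ is even and $\s(T_q)=\{\la_n\}_{n\in\Z_+^d}$, where $\la_n=\la_n^0+\mu_n$ for all but finitely many $n$.\\
(ii) There are $q\in{\cal O}$, a closed subspace $\bH'\subset\bH_{odd}$ of finite codimension, and a real-analytic injection of a neighborhood of zero in $\bH'$ into $\Iso(q)$ which sends $0$ to $q$.
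\end{theorem}

\rem We do not determine the global structure of $\Iso(0)$, nor which remainders $\mu'$ can be avoided for a general $\mu\in\cH$.
\vskip 4pt

Section 3 develops the matrix calculus and contains the proof of Theorem \ref{T1}. Theorem~\ref{T2} and Corollary \ref{C3} are proved in Section 4, and Theorem \ref{T4} in Section 5. Auxiliary facts on small denominators and function spaces are proved in the Appendix.

\section{Preliminaries and proof of Theorem \ref{T1}}

After a dilation of each variable, which preserves $\bH$, we have
$$
T_0=\sum_i\omega_i(2a_i^*a_i+1),\qquad a_i=\frac{x_i+\partial_i}{\sqrt2},\qquad a_i\psi_n=\sqrt{n_i}\,\psi_{n-1_i},
$$
where $1_i$ is the $i$-th basis vector. We identify operators, and in particular potentials, with their matrices $A_{mn}=(A\psi_n,\psi_m)$. The {\it $k$-th diagonal} of $A$ consists of the entries with $m-n=k$. We index it by the coordinatewise minimum $\nu=m\wedge n\in\Z_+^d$. The main diagonal part of $A$ is denoted by $\diag A$, and the diagonal matrix built from a sequence $\mu$ by $\diag\mu$. All auxiliary spaces are complex. Put
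$$
R=1+|m|+|n|,\qquad \rho=1+\max_i|\sqrt{m_i}-\sqrt{n_i}\,|.
$$
With $k=m-n$ and $\nu=m\wedge n$ we have
\begin{equation}\label{Elem}
\langle k_i\rangle\le C\rho^2\langle\nu_i\rangle^{1/2},\qquad
\langle m_i\rangle+\langle n_i\rangle\le C\rho^2\langle\nu_i\rangle,\qquad
R\le C\rho^2\langle\nu\rangle .
\end{equation}
A matrix is called {\it negligible} if its entries are $O(R^{-j})$ for every $j$.

We measure the smoothness of a matrix by the operations
$$
\delta_iA=[a_i,A],\qquad \bar\delta_iA=[A,a_i^*],\qquad Z_iA=a_i^*(\delta_iA)+(\bar\delta_iA)a_i .
$$
A {\it word} $\cD$ is a finite, possibly empty, product of these letters. In its order $\ord\cD$ each $\delta_i,\bar\delta_i$ counts $\frac12$ and each $Z_i$ counts $1$. A word acts on each diagonal separately and shifts its number $k$ by a fixed vector. A direct calculation gives
\begin{gather}
(Z_iA)_{mn}=(m_i+n_i)A_{mn}-2\sqrt{m_in_i}\,A_{m-1_i,n-1_i},\label{Zform}\\
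(m_i-n_i)A_{mn}=\sqrt{m_i}\,(\delta_iA)_{m-1_i,n}-\sqrt{n_i}\,(\bar\delta_iA)_{m,n-1_i}.\label{Off}
\end{gather}
Words map potentials to potentials:
\begin{equation}\label{OnPot}
\delta_iq=\bar\delta_iq=2^{-1/2}\partial_iq,\qquad Z_iq=x_i\partial_iq-\tfrac12\partial_i^2q .
\end{equation}
The matrices whose entries are $O(R^C\rho^{-j})$ for some $C$ and all $j$ form an algebra acting on rapidly decreasing sequences. All products below are taken in this algebra. The letters $\delta_i,\bar\delta_i$ are derivations, and $Z_i(AB)=(Z_iA)B+A(Z_iB)-2(\bar\delta_iA)(\delta_iB)$. Hence
\begin{equation}\label{Leib}
\cD(AB)=(\cD A)B+\sum c_{\cD',\cD''}(\cD'A)(\cD''B),\qquad \ord\cD'+\ord\cD''=\ord\cD,\quad\ord\cD''>0,
\end{equation}
and similarly with the roles of $A$ and $B$ exchanged.

Write $q(x)=\int\hat q(\xi)e^{ix\cdot\xi}d\xi$. We say that $q$ has {\it parity} $k$ if it is multiplied by $(-1)^{k_i}$ under $x_i\mapsto-x_i$ for each $i$. Let $J_kq$ be the $k$-th diagonal of $q$; it depends only on the component of parity $k$. For $0\le\kappa<1$ put
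$$
w_\kappa(\xi)=\prod_i 2|\xi_i|^{-1}\min(1,|\xi_i|)^\kappa .
$$

\begin{lemma}\label{Lag}
Let $k\in\Z^d$, and let $q$ range over tempered distributions of parity $k$.\\
(i) $J_k$ is a unitary operator from $\{q:\hat q\in L^2(w_0)\}$ onto $\ell^2(\Z_+^d)$.\\
(ii) If $J_kq=0$, then $\hat q=0$ outside the coordinate hyperplanes.\\
(iii) For $0<\kappa<1$ we have $\|\Pi^{-\kappa}J_kq\|_{\ell^2}\le C\|\hat q\|_{L^2(w_\kappa)}$, where $C$ does not depend on $k$.
\end{lemma}

\begin{proof}
In one variable, for $k\ge0$, we use the classical formula (see \cite[Sect.~1.9]{Fo})
$$
\int_\R\psi_{n+k}\psi_ne^{ix\xi}dx=(i\,{\rm sgn}\,\xi)^k\,\ell_n^k(\xi^2/2),\qquad
\ell_n^k(t)=\Bigl(\frac{n!}{(n+k)!}\Bigr)^{1/2}t^{k/2}e^{-t/2}L_n^k(t).
$$
The Laguerre functions $\ell_n^k$, $n\ge0$, form an orthonormal basis of $L^2(\R_+)$. With $t=\xi^2/2$ we get $q_{n+k,n}=2i^k\int_0^\infty\xi^{-1}\hat q(\xi)\ell_n^k(t)dt$, which is (i).

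To prove (iii), let $\|\hat q\|_{L^2(w_\kappa)}=1$ and $N\ge1$. By (i), the part of $\hat q$ on $|\xi|\ge1/N$ produces a sequence of $\ell^2$ norm at most $N^{\kappa/2}$. The remaining part has $L^1$ norm at most $CN^{\kappa/2-1}$, and this bounds each of its matrix entries. Thus $\sum_{n<N}|q_{n+k,n}|^2\le CN^\kappa$, and summation over dyadic $N$ gives (iii). Statements (i) and (iii) pass to tensor products of Hilbert spaces, so they hold for every $d$.

If $J_kq=0$, then the even distribution $\hat q\prod\xi_i^{|k_i|}$ annihilates $e^{-\xi\cdot\xi/4}$ times any even polynomial, and hence times any polynomial. So it vanishes, which gives (ii).
\end{proof}

From now on the indices of norms run over $\frac12\Z_+$. Let $X_\kappa$ be the Fr\'echet space of tempered distributions for which all the norms
$$
\|q\|_{s,\kappa}=\max_{\ord\cD\le s}\|\widehat{\cD q}\|_{L^2(w_\kappa)}
$$
are finite. Let $\cP_\kappa$ be the space of matrices $A$ such that, for each $k$, the $k$-th diagonal of $A$ equals $J_kA^k$ for some $A^k\in X_\kappa$ of parity $k$, and all the norms
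$$
\|A\|_{s,\kappa}=\sup_k\|A^k\|_{s,\kappa}=\max_{\ord\cD\le s}\|\cD A\|_{0,\kappa}
$$
are finite. The potentials $A^k$ are unique by Lemma \ref{Lag} (ii). We have $X_\kappa\subset\cP_\kappa$. The two norms of a potential are equivalent, and they coincide if it is even. Put
$$
EA=A^0 .
$$
Thus {\it $EA$ is the even potential with the same main diagonal as $A$, and $\|EA\|_{s,\kappa}\le\|A\|_{s,\kappa}$.} We write $\|\cdot\|_s^*=\|\cdot\|_{s,0}$. Clearly, $\|\cdot\|_{s,\kappa}\le\|\cdot\|_s^*$.

\begin{lemma}\label{Entries}
(i) A matrix $A$ belongs to $\cP_0$ if and only if, for each word $\cD$, the $\ell^2$ norms of the diagonals of $\cD A$ are bounded. Their supremum over all diagonals and all words of order at most $s$ equals $\|A\|_s^*$. In particular, negligible matrices belong to $\cP_0$ and satisfy
\begin{equation}\label{Crude}
\|A\|_s^*\le C_s\sup_{m,n}R^{s+d}|A_{mn}|.
\end{equation}
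(ii) If $0<\kappa<1$ and $A\in\cP_\kappa$, then
\begin{equation}\label{Point}
\rho^{2s}|A_{mn}|\le C_{s,\kappa}\,\Pi(m\wedge n)^{\kappa-1/2}\,\|A\|_{s+d,\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
(i) Lemma \ref{Lag} (i) gives the necessity and the formula for the norm. Conversely, it defines $A^k$ with Fourier transform in $L^2(w_0)$. We show by induction on the length of $\cD$ that $\widehat{\cD A^k}\in L^2(w_0)$. By Lemma \ref{Lag} (i) and (ii), this distribution agrees with a function from $L^2(w_0)$ outside the coordinate hyperplanes. By (\ref{OnPot}), a letter acts on Fourier transforms as $i\xi_i/\sqrt2$ or as $\xi_i^2/2-1-\xi_i\partial_{\xi_i}$. If $f,g\in L^2_{loc}(\R^d)$ and $\xi_i\partial_{\xi_i}f=g$ outside the hyperplanes, then this holds everywhere. To see it, multiply $f$ by cutoffs $\prod_j\chi(\xi_j/\ve)$ which vanish near the hyperplanes; their derivatives $\xi_i\partial_{\xi_i}$ are bounded and tend to zero almost everywhere. This completes the induction. For (\ref{Crude}), note that a letter of order $j$ costs a factor $CR^j$, and that $R^{-d}$ is square summable along each diagonal, uniformly in $k$.

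(ii) Let $f_\nu$ be a diagonal of $A$. By (\ref{Zform}), $|f_\nu|\le|f_{\nu-1_i}|+|(Z_if)_\nu|/(2\nu_i)$ for $\nu_i\ge1$. Iterate this down to a point whose $i$-th coordinate lies between $\nu_i/2$ and $\nu_i$, and average over that point. Doing so in each variable, we obtain
$$
|f_\nu|\le\frac C{\Pi(\nu)}\sum_{\beta\in\{0,1\}^d}\ \sum_{\nu'\le\nu}|(Z^\beta f)_{\nu'}|
\le C\,\Pi(\nu)^{\kappa-1/2}\max_\beta\|\Pi^{-\kappa}Z^\beta f\|_{\ell^2}.
$$
Lemma \ref{Lag} (iii) now gives the case $s=0$. The general case follows by induction, on dividing (\ref{Off}) by $\sqrt{m_i}+\sqrt{n_i}$.
\end{proof}

The following proposition, proved in A.4, connects these spaces with those of Section 2.

\begin{proposition}\label{Spaces}
As a Fr\'echet space, $\bH$ is the real part of $\bigcap_{0<\kappa<1}X_\kappa$. The mapping $J_0:\bH_{even}\to\cH$ is a bijection. The preimages of finitely supported sequences are dense in $\bH_{even}$.
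\end{proposition}

Until the Appendix we fix
$$
\gamma=\eta/28,\qquad\kappa=\gamma/d,\qquad X=X_\kappa,\qquad\cP=\cP_\kappa,\qquad\|\cdot\|_s=\|\cdot\|_{s,\kappa}.
$$
In A.2 we construct smoothing operators $S_\theta$, $\theta\ge1$, on $X$ which preserve parity and reality. They act on $\cP$ diagonal by diagonal. For integers $0\le s\le s'$,
\begin{equation}\label{Smooth}
\|S_\theta A\|_{s'}\le C\theta^{s'-s}\|A\|_s,\qquad
\|A-S_\theta A\|_s\le C\theta^{s-s'}\|A\|_{s'},\qquad
\|A\|_j\le C\|A\|_s^{1-\tau}\|A\|_{s'}^\tau,
\end{equation}
where $j=(1-\tau)s+\tau s'\in\frac12\Z_+$, $0\le\tau\le1$ and $C=C(s,s')$.

Next, let
$$
[W]_{s,b}=\max_{\ord\cD\le s}\ \sum_k\ \sup_{m-n=k}R^b\,|(\cD W)_{mn}|,\qquad [W]_s=[W]_{s,\gamma}.
$$
Let $\cW$ be the space of matrices for which all $[W]_s$ are finite. These matrices are bounded on $\ell^2$, and by (\ref{Off}) their entries are $O(\rho^{-j})$ for all $j$. Define
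$$
(\G A)_{mn}=\frac{A_{mn}}{2\omega\cdot(m-n)}\quad(m\ne n),\qquad(\G A)_{nn}=0,
$$
so that $[T_0,\G A]=A-\diag A$.

\begin{lemma}\label{Prod}
Let $A\in\cP$ and $V,W\in\cW$. Then $AW,WA\in\cP_0$, and
\begin{gather}
[\G A]_{s,6\gamma}\le C_s\|A\|_{s+2d},\label{Gam}\\
\|AW\|_s^*+\|WA\|_s^*\le C\|A\|_s[W]_0+C_s\sum_{j<s}\|A\|_j[W]_{s-j},\label{PW}\\
[VW]_s\le[V]_s[W]_0+C_s\sum_{j<s}[V]_j[W]_{s-j}.\label{WW}
\end{gather}
The constant $C$ in (\ref{PW}) does not depend on $s$.
\end{lemma}

\begin{proof}
Let $\nu_i$ be the largest coordinate of $\nu=m\wedge n$. Split $\langle\nu_i\rangle^{-1/2}$ into $\langle\nu_i\rangle^{-\eta/4}$ and $\langle\nu_i\rangle^{-(1-\eta/2)/2}$. Apply the last inequality of (\ref{Elem}) to the first factor, and the first inequality to all other factors of $\Pi(\nu)^{-1/2}$. This gives
$$
\Pi(\nu)^{-1/2}\le C\rho^{2d}R^{-7\gamma}\langle k\rangle^{\eta/2}\Pi(k)^{-1}.
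$$
Since $\Pi(\nu)^\kappa\le R^\gamma$, estimate (\ref{Point}) yields
$$
R^{6\gamma}|(\cD A)_{mn}|\le C\langle k\rangle^{\eta/2}\Pi(k)^{-1}\|A\|_{s+2d},\qquad\ord\cD\le s .
$$
If $\cD$ shifts the diagonals by $k_0$, then $\cD\G A$ is obtained from $\cD A$ by dividing the diagonal $k+k_0$ by $2\omega\cdot k$ for $k\ne0$, and deleting the diagonal $k_0$. Hence (\ref{Gam}) follows from Lemma~\ref{Sum}.

Let $c_l=\sup_{m-n=l}R^\gamma|W_{mn}|$, so that $\sum c_l=[W]_0$. Then
$$
|(AW)_{n+k,n}|\le\sum_lc_l\,\Pi\bigl((n+k)\wedge(n+l)\bigr)^{-\kappa}|A_{n+k,n+l}| .
$$
By Minkowski's inequality and Lemma \ref{Lag} (iii), each diagonal of $AW$ has $\ell^2$ norm at most $C\|A\|_0[W]_0$. The same holds for $WA$. Now (\ref{Leib}) and Lemma \ref{Entries} (i) give (\ref{PW}). Finally, $R(m,n)\le R(m,l)R(l,n)$ implies $[VW]_0\le[V]_0[W]_0$, and (\ref{Leib}) gives (\ref{WW}).
\end{proof}

\begin{lemma}\label{Inv}
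There is $\ve_0\in(0,\frac14)$ with the following property. Let $U=1+W$, where $W\in\cW$ and $[W]_0\le2\ve_0$. Then $U^{-1}=1+V$ with $V\in\cW$, and $E_U:e\mapsto E(U^{-1}eU)$ is an automorphism of $X_{even}$. Moreover,
\begin{gather*}
[V]_s\le2[W]_s+C_s\sum_{j<s}[V]_j[W]_{s-j},\\
\|e\|_s\le2\|E_Ue\|_s+C_s\sum_{j+j'+j''=s,\ j<s}\|e\|_j(1+[V]_{j'})(1+[W]_{j''}).
\end{gather*}
\end{lemma}

\begin{proof}
Suppose that a linear operator satisfies $\|{\cal K}f\|_s\le\frac12\|f\|_s+b_s\|f\|_{s-1/2}$ for all $s$, with $b_0=0$. For small $t>0$ it is a strict contraction in the norm $\sum_{j\le s}t^j\|f\|_j$. So the Neumann series for $(1+{\cal K})^{-1}$ converges in every norm. By Lemma \ref{Prod}, for small $\ve_0$ this applies to the equation $V+VW=-W$ in $\cW$, and then to $E_Ue=e+E(Ve+eW+VeW)$. The estimates follow from these two equations.
\end{proof}

Such $U$ and $U^{-1}$ are bounded and preserve the rapidly decreasing sequences, which form a core for any bounded perturbation of $T_0$. Therefore a matrix identity $T_qU=U\wt T$, with $\wt T-T_0$ bounded, implies that $T_q$ and $\wt T$ have the same eigenvalues with the same algebraic multiplicities.

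The next proposition is a normal form at high energies; compare \cite{BLR} for anharmonic oscillators. The case $t=0$ serves the direct problem and the case $t=1$ the inverse one.

\begin{proposition}\label{NF}
Let $q\in\bH$ and $t\in\{0,1\}$. There are real matrices $Y\in\cP_0$, $B\in\cP$ and $K$ such that $\diag B=0$, $[\G B]_0\le\ve_0$, $K$ is negligible, and
$$
T_{q+e}U=U(T_0+M+K),\qquad U=1+\G B,\quad e=-tEY,\quad M=\diag(q+(1-t)Y).
$$
One can take $Y$ in any given neighborhood of zero in $\cP_0$.
\end{proposition}

\begin{proof}
Choose a real $\phi\in C_0^\infty(\frac12,2)$ with $\sum_{j\in\Z}\phi(2^{-j}y)=1$ for $y>0$. Put $\phi_N=\diag\phi(\langle n\rangle/N)$. For a large $N_0$ define
$$
\wt\G A=\sum_{N=2^j\ge N_0}(\G S_{\theta(N)}A)\,\phi_N,\qquad\theta(N)=N^{\gamma/(d+1)}.
$$
Lemma \ref{Symb} with $g=(\langle n\rangle/N)^{5\gamma}$ and (\ref{Leib}) give $[W\phi_N]_s\le C_sN^{-5\gamma}[W]_{s,6\gamma}$. Also, $\|S_\theta A\|_{s+2d+1}\le C_s\theta^{2d+2}\|A\|_s$ for all $s\in\frac12\Z_+$. By (\ref{Gam}),
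\begin{equation}\label{Gain}
[\wt\G A]_{s+1}\le C_sN_0^{-\gamma}\|A\|_s .
\end{equation}
If $\diag A=0$, then the matrix
$$
A-[T_0,\wt\G A]=A\Bigl(1-\sum_N\phi_N\Bigr)+\sum_N(A-S_{\theta(N)}A)\phi_N
$$
has entries $O(\rho^{-j}\langle n\rangle^{-j})$ for all $j$, by (\ref{Point}) and (\ref{Smooth}). By (\ref{Elem}) it is negligible.

Given $Y\in\cP$, define $e$ and $M$ as in the statement, and put
$$
A=M-q-e-Y,\qquad\Phi(Y)=(q+e)\wt\G A-(\wt\G A)M .
$$
Then $\diag A=0$. The matrices $e,M,A$ are affine functions of $Y$, with Lipschitz constants at most $3$ in every norm. By (\ref{PW}) and (\ref{Gain}), for large $N_0$ the mapping $\Phi$ preserves the set $\|Y\|_0\le1$ and contracts it in the norm $\|\cdot\|_0$. On this set, for $s>0$,
$$
\|\Phi(Y)\|_s\le\|\Phi(Y)\|_s^*\le N_0^{-\gamma}\bigl(C\|Y\|_s+C_s(1+\|Y\|_{s-1/2})^2\bigr),
$$
where the constants depend on $q$, and $C$ does not depend on $s$. By induction on $s$, the iterates $\Phi^j(0)$ are bounded in every norm, uniformly in large $N_0$. By interpolation they converge in $\cP$ to a real fixed point $Y$, and $\|Y\|_s^*=O(N_0^{-\gamma})$ for each $s$.

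Put $B=[T_0,\wt\G A]$. Then $B-A$ is negligible, so $B\in\cP$, and $\G B=\wt\G A$ is small by (\ref{Gain}). Finally,
$$
T_{q+e}U-U(T_0+M)=B+q+e-M+\Phi(Y)=B-A,
$$
and we take $K=U^{-1}(B-A)$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T1}}]
Let $M$ be a bounded real diagonal matrix and let $K$ be negligible. Put $r_n=\sum_m|K_{nm}|$. Looking at a largest component of an eigenvector, we see that for $0\le\tau\le1$ the eigenvalues of $T_0+M+\tau K$ lie in the discs $|z-\la_n^0-M_{nn}|\le r_n$. This family of discs is locally finite and $\sum r_n<\infty$, so the components of its union have bounded diameters. Consequently, the component which contains the $n$-th disc involves only indices $m$ with $\langle m\rangle\asymp\langle n\rangle$, and its diameter decreases rapidly in $n$. The Riesz projections are continuous in $\tau$, so each component contains as many eigenvalues as discs. Thus the eigenvalues of $T_0+M+K$ can be written as $\la_n^0+M_{nn}+\mu'_n$ with $\mu'$ rapidly decreasing.

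For (i), use Proposition \ref{NF} with $t=0$. The sequence $M_{nn}$ is $J_0E(q+Y)$, which belongs to $\cH$ by Proposition \ref{Spaces}. For (ii), use it with $t=1$ and $q=p+J_0^{-1}\mu$. Then $M=\diag\mu$, and the required even potential is $J_0^{-1}\mu-EY\in\bH_{even}$.
\end{proof}

\section{Inverse problem near the operator $T_0$}

We begin with an existence statement which will also be used in Section 5. Fix $L\ge0$. Call an index $n$ {\it low} if $\la_n^0\le L$, and {\it high} otherwise. For Theorem \ref{T2} we need only $L=0$, when there are no low indices.

Let $q\in X$, and let $\mu$ be a rapidly decreasing complex sequence which vanishes at the low indices. Put $M=\diag\mu$ and $\la_n=\la_n^0+\mu_n$. If $|\la_m^0-\la_n^0|\le1$, then $|m-n|\le C\min(\langle m\rangle,\langle n\rangle)$. So (\ref{Dio}) shows, after decreasing $\ve_0$, that
\begin{equation}\label{Sep}
|\la_m-\la_n|\ge c\,(\langle m\rangle^{-d}+\langle n\rangle^{-d}),\qquad m\ne n,\quad|\mu|_d\le\ve_0 .
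\end{equation}

The unknown is a triple $u=(B,e,K)$. Here $B\in\cP$, $\diag B=0$, $e\in X_{even}$, and $K_{mn}=0$ unless both indices are low. We put $\|u\|_s=\|B\|_s+\|e\|_s+\|K\|_{op}$ and let $S_\theta$ act trivially on $K$. Then (\ref{Smooth}) holds for triples. With $U=1+\G B$ and $\wt T=T_0+M+K$, define
\begin{equation}\label{F}
F(u)=T_{q+e}U-U\wt T=B+q+e-M-K+(q+e)\G B-(\G B)(M+K)\in\cP .
\end{equation}
The subscript $low$ denotes the block in which both indices are low.

\begin{proposition}\label{NM}
For each integer $r\ge7d$ there is an integer $J$, independent of $L$, with the following property. Let $\La\ge L+2$ and $u_0=(B_0,e_0,K_0)$ satisfy
\begin{gather*}
|\mu|_d\le\ve_0,\qquad[\G B_0]_0\le\ve_0,\qquad\|q\|_J+|\mu|_J+\|u_0\|_J\le\La,\qquad\|F(u_0)\|_0\le\La^{-J},\\
\|((T_0+K_0)_{low}-\la_n)^{-1}\|_{op}\le\La\quad\text{for all high }n .
\end{gather*}
Then there is $u=(B,e,K)$ such that $F(u)=0$, $[\G B]_0\le2\ve_0$ and $\|u-u_0\|_r\le\La^{-1}$. For fixed $r,L,\La,u_0$, it is an analytic function of $(q,\mu)$ in the interior of the set defined by the assumptions. It is real for real data, and $u=u_0$ if $F(u_0)=0$.
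\end{proposition}

\begin{proof}
Put $\s=7d$. We work in the ball $\cB=\{\|u-u_0\|_\s\le c/\La\}$, where $c\le\frac12$ is so small that $[\G B]_0\le2\ve_0$ in $\cB$. In this ball $\|(\wt T_{low}-\la_n)^{-1}\|_{op}\le2\La$ for high $n$. By $\La_s$ we denote various constants which are at most $(\La+\|q\|_{s+\s}+|\mu|_{s+2\s})^{C_s}$. Note that (\ref{Crude}) gives $\|K\|_s\le C_s\La^{s+d}\|K\|_{op}$ and $\|M\|_s\le C_s|\mu|_{s+d}$.

\step{1. The homological equation.}
Let $G\in\cP$ and $\diag G=0$. We solve
\begin{equation}\label{Hom}
[\wt T,W']=G_{low}-G,\qquad W'_{low}=0,\quad\diag W'=0 .
\end{equation}
For distinct high $m,n$ put $W'_{mn}=-G_{mn}/(\la_m-\la_n)$. For high $n$, the low part of the $n$-th column is found by inverting $\wt T_{low}-\la_n$, and so is the low part of the $n$-th row. We claim that $B'=[T_0,W']$ belongs to $\cP$ and
\begin{equation}\label{HomEst}
W'=\G B',\qquad\|B'\|_s\le\La^{C_s}(1+|\mu|_{s+2d})\|G\|_{s+3d}.
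\end{equation}
By (\ref{Crude}), it suffices to bound $R^{s+d}|(B'+G)_{mn}|$ by the right-hand side. For distinct high $m,n$ we have $(B'+G)_{mn}=G_{mn}(\mu_m-\mu_n)/(\la_m-\la_n)$. Hence (\ref{Sep}) and (\ref{Elem}) give
$$
R^{s+d}|(B'+G)_{mn}|\le C_s|\mu|_{s+2d}\,\rho^{2(s+2d)}|G_{mn}|,
$$
and we apply (\ref{Point}). If $m$ is low, then $|(B'+G)_{mn}|\le C\La R\sum_{l\ {\rm low}}|G_{ln}|$. There are at most $C\La^d$ low indices $l$, and $R(m,n)\le C\La^2\rho(l,n)^2$ for each of them. So (\ref{Point}) applies again. The case of low $n$ is symmetric.

\step{2. The Newton direction.}
For $u\in\cB$ write $F=F(u)$ and put
$$
\dot e=-E_U^{-1}E(U^{-1}F),\qquad G=U^{-1}(\dot eU+F).
$$
Then $\diag G=0$. Take $W',B'$ from Step 1 and set
$$
\Theta=-\diag(UW'),\quad W=W'+\Theta,\quad\dot B=BW+UB',\quad\dot K=G_{low}+[K,\Theta].
$$
Since $\diag U=1$, we have $\diag(UW)=0$. Also $\dot B=[T_0,UW]$, so that $\G\dot B=UW$. Let $v(u)=(\dot B,\dot e,\dot K)$. Using $T_{q+e}U=U\wt T+F$ and (\ref{Hom}), we get
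\begin{equation}\label{Newt}
F'(u)v=U\bigl([\wt T,W]+U^{-1}\dot eU-\dot K\bigr)+FW=-F+FW .
\end{equation}

Let $s\ge1$ be an integer, and define $\vartheta$ by $\vartheta^s=1+\|u\|_{s+\s}$. We say that an object has {\it reserve} $h$ if its $j$-th norm is at most $\La_s\vartheta^{(j-h)_+}$ for all $j\le s+h$. By interpolation, $u$ has reserve $\s=7d$. Since $(j-h)_++(j'-h)_+\le(j+j'-h)_+$, the products of Lemma \ref{Prod} and the inversions of Lemma \ref{Inv} preserve the reserve. The operation $\G$ lowers it by $2d$, and (\ref{HomEst}) lowers it by $3d$. Thus $U-1$, $U^{-1}-1$, $F$, $\dot e$ and $G$ have reserve $5d$, the matrix $B'$ has reserve $2d$, and $W$ and $v$ have reserve $0$. In particular,
\begin{equation}\label{Tame}
\|F(u)\|_s+\|v(u)\|_s\le\La_s(1+\|u\|_{s+\s}).
\end{equation}
The chain $F\mapsto G\mapsto B'\mapsto(W,v)$ is linear for fixed $u$. Following it in the norms of orders $5d$, $2d$ and $0$, we get $[W]_0+\|v\|_0\le\La_0\|F\|_{5d}$. Together with (\ref{Newt}) this gives
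\begin{equation}\label{Quad}
\|v\|_0\le\La_0\|F\|_\s,\qquad\|F+F'(u)v\|_0\le\La_0\|F\|_\s^2 .
\end{equation}
Finally, (\ref{F}) is a quadratic polynomial in $u$. By Lemma \ref{Prod}, for every triple $w$,
\begin{equation}\label{Tay}
\|F'(u)w\|_0\le\La_0\|w\|_\s,\qquad\|F(u+w)-F(u)-F'(u)w\|_0\le\La_0\|w\|_\s^2 .
\end{equation}

\step{3. The iteration.}
Put $a=4r+20$, $b=2\s+2$, $s_*=(a+b+1)\s$, and
$$
\theta_0=\La^{J/a},\qquad\theta_{j+1}=\theta_j^{3/2},\qquad u_{j+1}=u_j+S_{\theta_j}v(u_j).
$$
If $J\ge s_*+2\s$, then the finitely many constants in the induction below are bounded by a power of $\La$ which does not depend on $J$. We choose $J$ so that they, and $\La/c$, are at most $\theta_0/4$. We claim that
$$
u_j\in\cB,\qquad\|F(u_j)\|_0\le\theta_j^{-a},\qquad1+\|u_j\|_{s_*+\s}\le\theta_j^b .
$$
This holds for $j=0$. Assume it up to $j$, and drop the index $j$. From (\ref{Tame}), (\ref{Smooth}) and (\ref{Quad}) we obtain in turn
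\begin{gather*}
\|F\|_{s_*}+\|v\|_{s_*}\le\theta^{b+1},\qquad\|F\|_\s\le\theta^{2-a},\qquad\|v\|_0\le\theta^{3-a},\\
\|S_\theta v\|_r\le\theta^{r+4-a}\le\theta^{-2},\qquad\|v-S_\theta v\|_\s\le\theta^{\s+b+2-s_*}.
\end{gather*}
Since $\sum\theta_j^{-2}\le\theta_0^{-1}\le c/\La$, we have $\|u_{j+1}-u_0\|_r\le c/\La$. By (\ref{Quad}) and (\ref{Tay}),
$$
\|F(u_{j+1})\|_0\le\theta^{5-2a}+\theta^{\s+b+3-s_*}+\theta^{2r+9-2a}\le\theta^{-3a/2}.
$$
Moreover, (\ref{Tame}) and (\ref{Smooth}) give, for $s=s_*$,
\begin{equation}\label{High}
1+\|u_{j+1}\|_{s+\s}\le\theta_j^{\s+1}(1+\|u_j\|_{s+\s}).
\end{equation}
As $\theta_j^{\s+1+b}=\theta_{j+1}^b$, the claim follows.

For any other integer $s$, inequality (\ref{High}) holds for all large $j$. Hence $\|u_j\|_s=O(\theta_j^b)$ for every $s$, with the same $b$. Interpolating with $\|u_{j+1}-u_j\|_0\le\theta_j^{-2}$, we see that $u_j$ converges in every norm, locally uniformly in $(q,\mu)$. The limit solves $F(u)=0$. Each $u_j$ is analytic in $(q,\mu)$, is real for real data, and equals $u_0$ if $F(u_0)=0$. The limit inherits these properties.
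\end{proof}

For uniqueness we must extract information from the spectrum as a set, without labels.

\begin{lemma}\label{Rig}
There are an integer $s_1$ and constants $\ve_1,C>0$ with the following property. Let $q\in\bH$ and $\mu\in\gs$, and let every eigenvalue of $T_q$ be one of the numbers $\la_n=\la_n^0+\mu_n$. Suppose that $T_qU=U(T_0+M+P)$, where $U$ is as in Lemma \ref{Inv}, $M=\diag\mu$, $P\in\cP$ and $|\mu|_{s_1}+\|P\|_{s_1}\le\ve_1$. Then $\|EP\|_0\le C\|P\|_{s_1}^2$.
\end{lemma}

\begin{proof}
Fix an integer $\ell\ge d/\gamma$. Put $s_1=5d\ell+3d$ and $\ve=\|P\|_{s_1}$. Define $\G_\mu$ in the same way as $\G$, with the denominators $\la_m-\la_n$, and let $\Omega=\diag\langle n\rangle^\gamma$. Estimate (\ref{HomEst}) with $L=0$, estimate (\ref{Gam}) and Lemma \ref{Symb} give
$$
[\G_\mu A]_s+[(\G_\mu A)\Omega]_s\le C\|A\|_{s+5d},\qquad s+5d\le s_1 .
$$
Define
$$
Y_0=0,\qquad Y_{j+1}=P-P\G_\mu Y_j+(\G_\mu Y_j)\diag Y_j,\qquad Q_j=(Y_{j+1}-Y_j)\Omega^j .
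$$
Right multiplication by $\Omega$ commutes with $\G_\mu$ and $\diag$. Hence $Q_0=P$ and
$$
Q_j=-P(\G_\mu Q_{j-1})\Omega+(\G_\mu Q_{j-1})\Omega\,\diag Y_j+(\G_\mu Y_{j-1})\Omega\,\diag Q_{j-1}.
$$
Each step uses $5d$ orders of smoothness, so (\ref{PW}) yields $\|Y_\ell-P\|_{3d}+\|Q_\ell\|_{3d}\le C\ve^2$. By (\ref{Point}) and (\ref{Elem}),
$$
\sum_m|(Q_\ell)_{mn}|^2\le C\ve^4\sum_m\rho^{-7d}\,\Pi(m)^{-1/2}\le C\ve^4 .
$$
Put $y_n=(Y_\ell)_{nn}$ and $U_1=1-\G_\mu Y_\ell$. Then
$$
(T_0+M+P)U_1-U_1(T_0+M+\diag y)=Y_{\ell+1}-Y_\ell=Q_\ell\,\Omega^{-\ell}.
$$
The columns of $U_1$ have norm at least $1$. So $UU_1\psi_n$ is an approximate eigenvector of the self-adjoint operator $T_q$, and for each $n$ there is an index $m(n)$ with
\begin{equation}\label{Quasi}
|\la_n+y_n-\la_{m(n)}|\le C\ve^2\langle n\rangle^{-d}.
\end{equation}

We show that $m(n)=n$. By (\ref{Point}), $|y_n|\le C\ve$ and $y_n\to0$. Hence $\langle m(n)\rangle\asymp\langle n\rangle$ and
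$$
z_n:=2\omega\cdot(m(n)-n)=y_n+O(\ve_1\langle n\rangle^{-d}).
$$
The identity $\delta_i^{2d}\diag y=\diag(\nabla_i^{2d}y)\,a_i^{2d}$ and (\ref{Point}) give $|\nabla_i^{2d}y_n|\le C\ve\langle n_i\rangle^{-d}$. Let $n_i$ be a largest coordinate of $n$. Then $|\nabla_i^{2d}z_n|\le C\ve_1\langle n\rangle^{-d}$. On the other hand, $\nabla_i^{2d}z_n=2\omega\cdot l$ for some $l\in\Z^d$ with $|l|\le C\langle n\rangle$. For small $\ve_1$, condition (\ref{Dio}) forces $l=0$. The same argument applies at all points $n+t1_i$, $t\in\Z_+$. Thus $z_{n+t1_i}$ is a polynomial in $t$. It tends to zero, so $z_n=0$ and $m(n)=n$.

Now (\ref{Quasi}) gives $\|y\|_{\ell^2}\le C\ve^2$. By Lemma \ref{Lag}, $\|EP\|_0\le\|y\|_{\ell^2}+\|Y_\ell-P\|_0\le C\ve^2$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T2}}]
The proof has two steps.

\step{1. Existence and analyticity.}
Apply Proposition \ref{NM} with $L=0$, $\La=2$, $r=7d$, $u_0=0$ and $q=p$. Since $F(0)=p-M$, its assumptions hold for $(p,\mu)$ in a complex neighborhood of zero. We obtain analytic functions $B(p,\mu)$ and $e(p,\mu)$ which vanish at zero and satisfy $T_{p+e}U=U(T_0+M)$. Hence $\s(T_{p+e})=\{\la_n^0+\mu_n\}$. The main diagonal of (\ref{F}) gives
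$$
e=E\bigl(M-(p+e)\G B+(\G B)M\bigr).
$$
By (\ref{Crude}) and (\ref{PW}), $e$ is analytic with values in $X_0$. By Proposition \ref{Spaces}, it is real-analytic with values in $\bH_{even}$.

\step{2. Uniqueness.}
Let $T_{p+f}$ have the same spectrum, and put $g=f-e(p,\mu)$ and $P=U^{-1}gU$. Then $T_{p+f}U=U(T_0+M+P)$. We choose $\cV$, and then $\cU$, so small that $e(\cU)\subset\cV$, $\|B\|_{s_1+2d}\le1$, and $|\mu|_{s_1}$ and $\|g\|_{2s_1}$ are small. Lemmas \ref{Inv} and \ref{Rig} and interpolation give
$$
\|g\|_0\le2\|EP\|_0\le C\|P\|_{s_1}^2\le C\|g\|_{s_1}^2\le C\|g\|_0\|g\|_{2s_1}\le\tfrac12\|g\|_0 .
$$
Thus $g=0$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{C3}}]
For even $q$ the operator $T_q$ is unitarily equivalent to $\bigoplus_\iota T_q^\iota$. So only $q=e(0,\mu)$ can have the required spectra. For this $q$, the eigenvalue $\la_n$ is simple by (\ref{Sep}), and therefore its eigenfunction $U\psi_n$ has a definite parity. Since $(U\psi_n,\psi_n)=1$, this parity is $n$.
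\end{proof}

\section{Perturbed oscillator with a large potential}

\begin{proof}[{\bf Proof of Theorem \ref{T4} (i)}]
By Proposition \ref{Spaces}, after a small change of the even part we may assume that $J_0q_0$ is finitely supported. Apply Proposition \ref{NF} with $t=1$. Its matrix $M$ is then negligible. So, after one more small even correction, we obtain $q_1$ in the interior of ${\cal O}$ such that
$$
T_{q_1}U_0=U_0(T_0+K_\infty),\qquad U_0=1+\G B_0,\quad[\G B_0]_0\le\ve_0,
$$
where $B_0$ and $K_\infty$ are real and $K_\infty$ is negligible.

Fix an integer $r\ge7d$ and let $L\to\infty$. Let $K_0$ be the part of $K_\infty$ on which $\la_m^0,\la_n^0\le L/2$. Replace $\mu_n$ by zero at the low indices. Take $q=q_1$, $u_0=(B_0,0,K_0)$ and $\La=L^{r+d+1}$. Every norm of $u_0$ stays bounded. The sequence $\mu$ and the matrix
$$
F(u_0)=U_0(K_\infty-K_0-M)
$$
are $O(L^{-j})$ for all $j$, in every norm of $\gs$ and $\cP_0$ respectively.

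The matrix $(T_0+K_0)_{low}$ is the direct sum of a block of norm at most $L/2+C$ and a diagonal block with entries $\la_m^0\in(L/2,L]$. By (\ref{Sep}), its resolvent at any $\la_n$ with high $n$ has norm $O(L^d)$. Thus for large $L$ the data lie in the interior of the set described in Proposition \ref{NM}.

Let $u=(B,e,K)$ be the resulting solution. The spectrum of $T_{q_1+e}$ consists of the numbers $\la_n^0+\mu_n$ with high $n$ and of the eigenvalues of $(T_0+K)_{low}$, which we label by the low indices. Subtracting (\ref{F}) at $u_0$ from (\ref{F}) at $u$, we get
$$
e=E\bigl(K-K_0-F(u_0)-e\G B-q_1\G(B-B_0)+(\G(B-B_0))(M+K_0)+(\G B)(K-K_0)\bigr).
$$
We have $\|u-u_0\|_r\le\La^{-1}$, and so $\|K-K_0\|_r^*\le CL^{r+d}\La^{-1}=C/L$. Lemma \ref{Prod} gives $\|e\|_{r-2d}^*=O(L^{-1})$. The real part of $X_0$ is continuously embedded in $\bH$. Hence $q_1+e$ lies in the interior of ${\cal O}$ if first $r$ and then $L$ are large enough.
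\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T4} (ii)}]
Keep $r,L,\La,u_0,\mu$ as above, and replace $q_1$ by $q_1+p$ with a small $p\in\bH_{odd}$. Proposition \ref{NM} gives real-analytic functions $e(p)$ and $K(p)$. As in Section 4, the main diagonal of (\ref{F}) shows that $e(p)$ is real-analytic with values in $\bH_{even}$. So $q(p)=q_1+p+e(p)\in{\cal O}$ for small $p$. Let $\Psi(p)$ be the finite vector of coefficients of the characteristic polynomial of $(T_0+K(p))_{low}$. It determines the spectrum of $T_{q(p)}$.

Choose a point $p_0$ of our neighborhood at which the rank of $d\Psi$ is maximal. Put $\bH'=\ker d\Psi(p_0)$, and let $\bH''$ be a finite-dimensional complement of $\bH'$ in $\bH_{odd}$. Select components $\Psi_1$ of $\Psi$ such that $d\Psi_1(p_0)$ is invertible on $\bH''$. The complex extension of $\Psi$ is bounded on a ball about $p_0$ in some continuous norm, and so is analytic with respect to this norm. The usual implicit function theorem gives a real-analytic mapping $h$ from a convex neighborhood of zero in $\bH'$ to $\bH''$, with $h(0)=0$, such that $\Psi_1(p_0+p+h(p))$ is constant.

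The rank is maximal, so $\ker d\Psi=\ker d\Psi_1$ near $p_0$. Hence $\Psi(p_0+p+h(p))$ is constant too. Thus $p\mapsto q(p_0+p+h(p))$ takes values in $\Iso(q(p_0))$. This mapping is injective, because the $\bH_{odd}$ component of its value determines $p$.
\end{proof}

\appendix
\section{Appendix}

\noindent{\bf A.1 Small denominators.} In a bounded set of frequencies, the inequality $|\omega\cdot k|\Pi(k)<|k|^\eta$ defines a subset of measure $O(|k|^{\eta-1}/\Pi(k))$. For $\eta<1$ these measures are summable, so (\ref{Dio}) holds almost everywhere by the Borel--Cantelli lemma. For rationally independent algebraic $\omega_i$, Schmidt's theorem \cite{S} gives $|\omega\cdot k|\prod_{i\ne i_0}\langle k_i\rangle^{1+\ve}\ge c_\ve>0$ for all $k\ne0$, all $i_0$ and all $\ve>0$. Taking for $k_{i_0}$ a coordinate of largest modulus, we get (\ref{Dio}) with any $\eta<1$.

\begin{lemma}\label{Sum}
Condition (\ref{Dio}) implies $\displaystyle\sum_{k\ne0}\frac{\langle k\rangle^{\eta/2}}{|\omega\cdot k|\,\Pi(k)}<\infty$.
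\end{lemma}

\begin{proof}
Consider the set where $2^{j_i}\le\langle k_i\rangle<2^{j_i+1}$ for all $i$, and let $j_*=j_{i_0}=\max j_i$. If $l\ne0$ is a point of this set or a difference of two such points, then
$$
|\omega\cdot l|\ge c\,\langle l_{i_0}\rangle^{\eta-1}\prod_{i\ne i_0}\langle l_i\rangle^{-1}\ge c\,2^{\eta j_*-|j|}.
$$
So the numbers $\omega\cdot k$ are separated from each other and from zero by this amount. Therefore the sum of $|\omega\cdot k|^{-1}$ over the set is at most $C(j_*+1)2^{|j|-\eta j_*}$, and the set contributes at most $C(j_*+1)2^{-\eta j_*/2}$ to the series. There are at most $(j_*+1)^d$ sets with a given $j_*$.
\end{proof}

\noindent{\bf A.2 Smoothing operators.} In each orthant put $|\xi_i|=e^{y_i}$, $f(y)=\hat q(\xi)$ and $h=1+\xi\cdot\xi$. By (\ref{OnPot}), on the Fourier side the words of order at most $s$ span the same space as the operators $\xi^\alpha\partial_y^\beta$ with $|\alpha|/2+|\beta|\le s$. Therefore
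\begin{equation}\label{Log}
\|q\|_{s,\kappa}\asymp\sum_{\rm orthants}\ \sum_{|\beta|\le s}\|h^{s-|\beta|}\partial_y^\beta f\|_{L^2(v\,dy)},\qquad v=\prod_i\min(1,e^{\kappa y_i}).
\end{equation}
The weights $h$ and $v$ change by bounded factors under bounded shifts of $y$, and $|\partial_y^\beta h|\le C_\beta h$. Take a real $\chi\in C_0^\infty(\R)$ equal to $1$ near zero. Take a real Schwartz function $\varphi$ on $\R^d$ with integral $1$ and all other moments zero. Define
$$
S_\theta f=\chi(h/\theta)\,(\varphi_\theta*f),\qquad\varphi_\theta(y)=\chi(y\cdot y)\,\theta^d\varphi(\theta y).
$$
The $y$-derivatives of $\chi(h/\theta)$ are bounded uniformly in $\theta$. An additional factor $h$, or an additional derivative placed on $\varphi_\theta$, costs at most $C\theta$. This gives the first estimate in (\ref{Smooth}). For the second one, use $h\ge c\theta$ on the support of $1-\chi(h/\theta)$, and apply Taylor's formula to $f-\varphi_\theta*f$; the moments of $\varphi_\theta$ differ from those of the delta function by $O(\theta^{-j})$ for all $j$. Optimizing in $\theta$ gives the third estimate for integer $j$. For the other $j$ it follows from $\|q\|_j^2\le C\|q\|_{j-1/2}\|q\|_{j+1/2}$, which is the Cauchy--Schwarz inequality in (\ref{Log}).

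\vskip 6pt\noindent{\bf A.3 Diagonal matrices.}

\begin{lemma}\label{Symb}
Let $g>0$ be a function on $\Z_+^d$ which changes by bounded factors under unit shifts. Suppose that $|\nabla^\alpha f_n|\le C_\alpha g(n)\prod\langle n_i\rangle^{-\alpha_i}$ for all $\alpha$. Then, for each word $\cD$ and each $\beta\in\{0,1\}^d$, the matrix $\delta^\beta\cD\diag f$ is supported on one diagonal, and its entries are $O(g(n)\prod\langle n_i\rangle^{-\beta_i/2})$. The constants depend only on $\cD$ and on the constants in the assumptions.
\end{lemma}

\begin{proof}
We say that a matrix has type $b\in\R^d$ if it is a finite sum of terms $(a^*)^\alpha(\diag f')a^{\alpha'}$, where $f'$ satisfies the assumption with the weight $g\prod\langle n_i\rangle^{b_i-(\alpha_i+\alpha_i')/2}$. The entries of such a matrix are $O(g\prod\langle n_i\rangle^{b_i})$. We have
$$
\delta_i\diag f'=\diag(\nabla_if')\,a_i,\qquad\bar\delta_i\diag f'=a_i^*\diag(\nabla_if'),\qquad\delta_ia_i^*=\bar\delta_ia_i=1,
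$$
and $\delta_i,\bar\delta_i$ annihilate the remaining $a_j,a_j^*$. So $\delta_i$ and $\bar\delta_i$ lower $b_i$ by $\frac12$, while $Z_i$ preserves the type.
\end{proof}

\noindent{\bf A.4 Proof of Proposition \ref{Spaces}.} Words preserve $\bH$, and $\bH\subset L^t$ for all $t>1$. By the Hausdorff--Young inequality, $\widehat{\cD q}\in L^{t'}$ for $q\in\bH$ and $2\le t'<\infty$. Since $w_\kappa\in L^{1+\kappa}(\R^d)$ for $0<\kappa<1$, H\"older's inequality gives a continuous embedding $\bH\subset X_\kappa$.

Conversely, let $q\in X_\kappa$. By (\ref{Log}) and the Sobolev embedding on unit cubes,
$$
|(\xi\partial_\xi)^\beta\hat q|\le C_\beta\prod_i|\xi_i|^{-\kappa/2}(1+|\xi_i|)^{-2}.
$$
Split $\hat q$ smoothly into pieces with $|\xi_i|\asymp t_i\in2^{\Z}$ and integrate by parts. We get
$$
|q(x)|\le C\prod_i\sum_{t_i}t_i^{1-\kappa/2}(1+t_i\langle x_i\rangle)^{-2}\le C\,\Pi(x)^{\kappa/2-1},
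$$
where $C$ is controlled by a norm of $q$ in $X_\kappa$. The same estimate applies to $x^\beta\partial^\alpha q$ with $\beta\le\alpha$, because these operators are linear combinations of words. This proves the first statement.

On the main diagonal, $Z_i=2n_i\nabla_i^-$, where $\nabla_i^-$ is the backward difference. The operator $n_i(n_i-1)\cdots(n_i-j+1)(\nabla_i^-)^j$ is a polynomial in $Z_i$. Hence (\ref{Point}), used for all small $\kappa>0$, shows that $J_0\bH_{even}\subset\cH$. The mapping $J_0$ is injective by Lemma \ref{Lag} (ii).

Let $\mu\in\cH$. Using a smooth partition of unity, write $\mu=\sum_N\mu^N$, where $N=(N_1,\dots,N_d)$ is dyadic and $\langle n_i\rangle\asymp N_i$ on the support of $\mu^N$. By Lemma \ref{Entries} (i), $\mu^N=J_0e^N$ for a real even $e^N\in X_0$. By Lemma \ref{Symb}, the $\ell^2$ norm of the only diagonal of $\delta^\beta\cD\diag\mu^N$ is $O(\prod N_i^{\ve-\beta_i/2})$ for every $\ve>0$. Therefore Lemma \ref{Lag} (i) gives
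$$
\int|\widehat{\cD e^N}|^2\prod_i(1+N_i\xi_i^2)\,w_0\,d\xi\le C\prod_iN_i^{2\ve}.
$$
Since $|\xi_i|^\kappa\le N_i^{-\kappa/2}(1+N_i\xi_i^2)$, we obtain $\|e^N\|_{s,\kappa}\le C\prod N_i^{\ve-\kappa/4}$. Taking $\ve<\kappa/4$, we see that $\sum e^N$ converges in every $X_\kappa$ with $\kappa>0$, and hence in $\bH_{even}$. Its sum is a preimage of $\mu$. This proves both the surjectivity and the density statement.\hfill$\square$

\begin{thebibliography}{GUW}
\bibitem[A]{A} V. Arnaiz, Spectral stability and semiclassical measures for renormalized KAM systems, arXiv:1811.12300.
\bibitem[BLR]{BLR} D. Bambusi, B. Langella, M. Rouveyrol, On the stable eigenvalues of perturbed anharmonic oscillators in dimension two, arXiv:2104.06330.
\bibitem[BLS]{BLS} J. Bellissard, R. Lima, E. Scoppola, Localization in $\nu$-dimensional incommensurate structures, Comm. Math. Phys. 88 (1983), 465--477.
\bibitem[CKK]{CKK} D. Chelkak, P. Kargaev, E. Korotyaev, Inverse problem for harmonic oscillator perturbed by potential, characterization, Comm. Math. Phys. 249 (2004), 133--196.
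\bibitem[CK]{CK} D. Chelkak, E. Korotyaev, The inverse problem for perturbed harmonic oscillator on the half-line, arXiv:math-ph/0508056.
\bibitem[C]{C} W. Craig, Pure point spectrum for discrete almost periodic Schr\"odinger operators, Comm. Math. Phys. 88 (1983), 113--131.
\bibitem[ERT]{ERT} G. Eskin, J. Ralston, E. Trubowitz, On isospectral periodic potentials in $\R^n$, Comm. Pure Appl. Math. 37 (1984), 647--676.
\bibitem[Fo]{Fo} G. B. Folland, Harmonic Analysis in Phase Space, Princeton University Press, 1989.
\bibitem[Fr]{Fr} K. O. Friedrichs, Perturbation of Spectra in Hilbert Space, Amer. Math. Soc., 1965.
\bibitem[GS]{GS} C. Gordon, D. Schueth, Isospectral potentials and conformally equivalent isospectral metrics on spheres, balls and Lie groups, J. Geom. Anal. 13 (2003), 300--328.
\bibitem[GU]{GU} V. Guillemin, A. Uribe, Some inverse spectral results for semi-classical Schr\"odinger operators, Math. Res. Lett. 14 (2007), 623--632.
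\bibitem[GUW]{GUW} V. Guillemin, A. Uribe, Z. Wang, Band invariants for perturbations of the harmonic oscillator, arXiv:1109.0567.
\bibitem[H]{H} H. Hezari, Inverse spectral problems for Schr\"odinger operators, Comm. Math. Phys. 288 (2009), 1061--1088.
\bibitem[KTV]{KTV} \c{S}. Kuru, A. Te\u{g}men, A. Ver\c{c}in, Intertwined isospectral potentials in an arbitrary dimension, J. Math. Phys. 42 (2001), 3344--3360.
\bibitem[L]{L} B. M. Levitan, Sturm--Liouville operators on the whole line, with the same discrete spectrum, Math. USSR-Sb. 60 (1988), 77--106.
\bibitem[MT]{MT} H. P. McKean, E. Trubowitz, The spectral class of the quantum-mechanical harmonic oscillator, Comm. Math. Phys. 82 (1982), 471--495.
\bibitem[P]{P} J. P\"oschel, Examples of discrete Schr\"odinger operators with pure point spectrum, Comm. Math. Phys. 88 (1983), 447--463.
\bibitem[PT]{PT} J. P\"oschel, E. Trubowitz, Inverse Spectral Theory, Academic Press, 1987.
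\bibitem[S]{S} W. M. Schmidt, Simultaneous approximation to algebraic numbers by rationals, Acta Math. 125 (1970), 189--201.
\bibitem[W]{W} Q. Wei, Generic spectral determination of semiclassical Schr\"odinger operators with $\Z_2$-symmetry, arXiv:2608.11111.
\bibitem[Z]{Z} E. Zehnder, Generalized implicit function theorems with applications to some small divisor problems, I, Comm. Pure Appl. Math. 28 (1975), 91--140.
\end{thebibliography}

\end{document}
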